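# Zero-cycles on families of surfaces with squarefree monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:X\to C$ be a family of surfaces over a curve over a number field. Assume that the geometric generic fibre has no abelian étale cover and that its Chow group of zero-cycles of degree $0$ is trivial. We show that when the monodromy group of its Picard lattice has squarefree order, the fibration theorem for zero-cycles holds without any approximation hypothesis on the fibres. The fibres need not be rational, and may be of general type. The proof extends reciprocity laws from zero-cycles to twisted vector bundles.

## Introduction

Let $X$ be a smooth proper variety over a number field $k$. By class field theory, the local classes of a zero-cycle on $X$ are orthogonal to the Brauer group of $X$. Colliot-Thélène and Sansuc [CTS] and Kato and Saito [KS] conjectured that they satisfy no other constraint.

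**Conjecture (E).** *The following complex is exact:*
$$\widehat{\mathrm{CH}_0(X)}\longrightarrow \widehat{\mathrm{CH}_{0,\mathbf A}(X)}\longrightarrow \mathrm{Hom}(\mathrm{Br}(X),\mathbf Q/\mathbf Z).$$

Saito [Sai] proved it for curves whose Jacobian has finite Tate–Shafarevich group. In higher dimension, most known cases descend from Salberger's work on conic bundles [Sal], which Colliot-Thélène [CT2] extended to base curves of positive genus.

Wittenberg [W, Théorème 1.4] proved (E) for a fibration $f:X\to C$ over such a curve under three hypotheses. The first is geometric: $A_0$ and $H^1(-,\mathbf Q/\mathbf Z)$ vanish for the geometric generic fibre. The second, called (a), asks for abelian splitting fields in the singular fibres. The third, called (b′), asks that adelic points of the smooth fibres be approximable by global zero-cycles. Harpaz and Wittenberg [HW] removed (a), and required (b′) only for adelic points orthogonal to the Brauer group. Ieronymou [Ie] studied the existence of zero-cycles for other classes of fibres.

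The approximation hypothesis is now what limits the theorem, already when the fibres are surfaces. As far as we know, the published unconditional results on it for such surfaces come from conic bundles or homogeneous spaces. They cover neither del Pezzo surfaces of degree $1$ nor non-rational surfaces with nonzero local Chow groups. For other surfaces there are results conditional on the finiteness of Tate–Shafarevich groups [CSS]. Much more is known over global function fields [TX].

In this article we remove the approximation hypothesis when the fibres are surfaces and the monodromy group of their Picard lattice has squarefree order (Theorem 1.1). The geometric hypothesis is exactly that of [W] and [HW], so Dolgachev and Barlow surfaces are allowed. The only arithmetic condition left on the fibres is the existence of a zero-cycle of degree $1$ when there is no Brauer–Manin obstruction. This is automatic if $f$ has a section. For example, (E) holds for the smooth proper models of
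$$x^2+y^3+z^5=a(t),$$
for every $a\in k(t)^*$, when $k$ contains the $30$th roots of unity.

One would like to allow every monodromy group and every relative dimension. We do not achieve this. Remark 5.2 locates the steps that need our restrictions.

The proof is by duality. A character of the local Chow groups of a surface $V$ that vanishes on global cycles is a *reciprocity law* on $V$. We show that reciprocity laws descend along Severi–Brauer schemes over any smooth base. Abel maps of curves on $V$ are such schemes, and this lets us evaluate a law on vector bundles twisted by a central simple algebra. We then vary the algebra while keeping the geometric bundle fixed. This compares the values of the law at different places, and moves all of them to one auxiliary place. There the Brauer–Manin condition becomes an identity in twisted $K$-theory.

Several ingredients are borrowed. Our definition of a reciprocity law is modelled on Wiesend's class groups [Wie]. The approximation argument on a curve in §2.2 is a simple case of the method of [Sal], [CT2] and [HW]. The use of the Merkurjev–Suslin theorems in §4 follows the approach to zero-cycles of Bloch [Bl] and Colliot-Thélène [CT1]. The kernel bundles of §3 are those of Lazarsfeld [La].

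The results are stated in §1. Descent is proved in §2 and applied to twisted bundles in §3. In §4 we describe local zero-cycles in terms of twisted $K$-theory, and in §5 we prove the theorems.

## 1. Preliminaries

### 1.1. Notation and conjectures

All fields have characteristic $0$. For an abelian group $M$ we put $\widehat M=\varprojlim M/n$. For a smooth proper variety $X$, we write $A_0(X)\subset\mathrm{CH}_0(X)$ for the classes of degree $0$. Over a number field, $\mathrm{CH}_{0,\mathbf A}(X)$ is the product of the groups $\mathrm{CH}_0(X_v)$, where $X_v=X\otimes k_v$ and the archimedean factors are taken modulo norms from $\bar k_v$.

We say that a surface $V$ over a field $K$ *satisfies* $(*)$ if it is smooth, projective and geometrically integral, and if
$$H^1(\bar V,\mathbf Q/\mathbf Z)=0\quad\text{and}\quad A_0(V_\Omega)=0,$$
where $\Omega$ is an algebraic closure of the function field of $\bar V$. Then $\Lambda=\mathrm{Pic}(\bar V)$ is a unimodular lattice, $H^2(\bar V,\mu_n)=\Lambda/n$, and $H^1(\bar V,\mu_n)=H^3(\bar V,\mu_n)=0$. We denote by $G(V)$ the image of $\mathrm{Gal}(\bar K/K)$ in $\mathrm{Aut}(\Lambda)$.

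### 1.2. Main statements

**Theorem 1.1.** *Let $X$ be a smooth, proper, irreducible variety over a number field $k$. Let $f:X\to C$ be a morphism to a smooth, proper, geometrically irreducible curve satisfying (E). Assume that:*

1. *the generic fibre $X_\eta$ is a surface satisfying $(*)$, and $G(X_\eta)$ has squarefree order;*
2. *for every closed point $c$ of a dense open subset of $C$, if $X_c$ has an adelic point orthogonal to $\mathrm{Br}(X_c)$, then it has a zero-cycle of degree $1$ over $k(c)$.*

*Then $X$ satisfies (E).*

Hypothesis 2 is weaker than hypothesis (b) of [W, Théorème 1.3]. It holds whenever $X_\eta$ has a zero-cycle of degree $1$. The theorem rests on the following result about a single surface.

**Theorem 1.2.** *Let $V$ be a surface over a number field $k$ that satisfies $(*)$ and has a zero-cycle of degree $1$. Let $\ell$ be a prime with $\ell^2\nmid |G(V)|$. Then every $\ell$-primary element of $\bigoplus_v A_0(V_v)$ that is orthogonal to $\mathrm{Br}(V)$ comes from $A_0(V)$. In particular, $V$ satisfies (E) if $|G(V)|$ is squarefree.*

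**Corollary 1.3.** *Assume that $k$ contains the $30$th roots of unity. Let $C$ be a curve as in Theorem 1.1, for instance $\mathbf P^1_k$, and let $a\in k(C)^*$. The smooth proper models of the threefold $x^2+y^3+z^5=a$ satisfy (E).*

Theorem 1.2 also gives information when $G(V)$ is large, for example the full Weyl group of $E_8$.

**Corollary 1.4.** *Let $V$ be a del Pezzo surface of degree $1$ over $k$. Ass that $G(V)$ contains the element acting as $-1$ on the orthogonal complement of the canonical class. Let $\ell$ be an odd prime, and let $v$ be a place whose decomposition group in $G(V)$ has order not divisible by $\ell^2$. Then every $\ell$-primary class in $A_0(V_v)$ comes from a global class that vanishes at all other places.*

**Remark 1.5.** Condition $(*)$ holds for geometrically rational surfaces, for Dolgachev surfaces [BKL] and for Barlow surfaces [Vo]. By Bloch's conjecture, a proof of which is announced in [OA], it should hold whenever $p_g=0$ and $H^1(\bar V,\mathbf Q/\mathbf Z)=0$. We do not use this.

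### 1.3. Reminders

We use the following results.

**(R1)** [HW, Theorem 8.3]. Let $f:X\to C$ be a morphism from a smooth, proper, irreducible variety to a curve as in Theorem 1.1. Assume that its geometric generic fibre is irreducible and satisfies the two vanishing conditions in $(*)$. Assume that for all closed points $c$ of a dense open subset, every adelic point of $X_c$ orthogonal to $\mathrm{Br}(X_c)$ has its class in the image of $\widehat{\mathrm{CH}_0(X_c)}$. Then $X$ satisfies (E).

**(R2)** [W, Lemme 2.3, Théorème 2.1, Lemme 1.8]. If $V/k$ satisfies $(*)$, a single integer kills $A_0(V_K)$ for all fields $K\supset k$, and $A_0(V_v)=0$ for almost all $v$. Over a local field, the class of an effective zero-cycle in $\mathrm{CH}_0/n$ is locally constant. For $V$, the class in $\mathrm{CH}_0$ is therefore locally constant.

**(R3)** [MS, Theorems 11.5 and 12.2]. Let $A$ be a central simple algebra of prime degree over a field $F$. An element $g\in F^*$ is a reduced norm from $A$ if and only if $[A]\cup(g)$ vanishes in $H^3(F,\mathbf Q/\mathbf Z(2))$.

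**(R4)** [CSSo, §1]. For a smooth integral variety $Z$, the group $\mathrm{CH}^2(Z)_{\rm tors}$ is a quotient of the group of generically trivial classes in $H^3(Z,\mathbf Q/\mathbf Z(2))$.

**(R5)** [MB, Théorème 1.3]. Let $Z/k$ be smooth and geometrically integral. Fix nonempty open subsets of $Z(k_v)$ for $v$ in a finite set $S$. There are a finite extension $F/k$, totally split above $S$, and a point of $Z(F)$ lying in the given open sets at all places above $S$.

For smooth $Z$ we also use the isomorphism $\mathrm{CH}^2(Z)=F^2K_0(Z)/F^3K_0(Z)$, where $F$ is the filtration by codimension of support [Fu, Example 15.3.6]. For a surface, it identifies $\mathrm{CH}_0$ with the subgroup of $K_0$ of classes of rank $0$ and trivial determinant.

**From now on, $k_v$ denotes the algebraic closure of $k$ in its completion at $v$.** This field has the same absolute Galois group and Brauer group as the completion, and it satisfies the implicit function theorem. On a smooth variety, its points are dense among the points over the completion.

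If $V$ satisfies $(*)$, this convention does not change $A_0(V_v)$. Injectivity follows by specialising rational equivalences. Surjectivity follows from (R2), applied to points of the Hilbert schemes of $V$.

## 2. Descent of reciprocity laws along Severi–Brauer schemes

### 2.1. Definitions and statement

Let $U$ be a variety over a field $K$. Its Suslin homology group $h_0(U)$ is the quotient of $Z_0(U)$ by the cycles $\varphi_*\mathrm{div}(h)$. Here $\varphi:R\to U$ is a morphism from a smooth affine curve, and $h$ is a rational function equal to $1$ on the boundary $\partial R=\bar R\setminus R$.

If $U$ is proper, then $h_0(U)=\mathrm{CH}_0(U)$. For a smooth affine curve, $h_0(R)=\mathrm{Pic}(\bar R,\partial R)$. Two consequences will be used. First, $h_0(R)/n$ embeds in $H^2_c(R,\mu_n)$. Second, over $k_v$, the class of an effective divisor in $h_0(R)/n$ is locally constant, because multiplication by $n$ is étale on the generalised Jacobian.

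Now let $U/k$ be smooth, quasi-projective and geometrically integral. Fix a model of $U$. A zero-cycle on $U_v$ is *integral* if its points are integral points of the model. For almost all $v$, this does not depend on the model.

A *reciprocity law* on $U$, or simply a *law*, is a family of homomorphisms $\psi_v:h_0(U_v)\to\mathbf Q/\mathbf Z$ with the following properties:

- one nonzero integer kills all the $\psi_v$, and $\psi_v=0$ for complex $v$;
- for almost all $v$, the map $\psi_v$ vanishes on integral cycles;
- $\sum_v\psi_v(p)=0$ for every $p\in Z_0(U)$.

Laws pull back along morphisms.

**Lemma 2.1.** *Let $\tilde U$ be an open subset of a vector bundle over $U$ whose complement has codimension at least $2$ in every fibre. A morphism from a smooth affine curve to $U$ lifts to $\tilde U$, and the lift can be prescribed at finitely many points. Every law on $\tilde U$ is the pull-back of a law on $U$.*

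*Proof.* The sections with the prescribed values take all possible values at every other point of the curve. A general one therefore avoids a subset of codimension $2$.

It follows that relations lift, and that two points of a fibre of $\tilde U\to U$ are joined by an affine line. Hence $h_0(\tilde U_K)=h_0(U_K)$ for all $K$. Closed points lift to $\tilde U$. So do integral points once the residue field is large, by Hensel's lemma. The assertion on laws follows. ∎

**Theorem 2.2.** *Assume that $k$ has a complex place. Let $\pi:Y\to U$ be the Severi–Brauer scheme of an Azumaya algebra. Every law on $Y$ is the pull-back of a law on $U$.*

Let $\psi$ be a law on $Y$, killed by $n$. Let $d$ be the degree of the algebra, and put $n'=nd$. Complex places are omitted from the sums below.

We shall use two remarks. For every zero-cycle $e$ on $U_v$, the cycle $de$ lifts to $Y_v$, so $n'e$ lifts to a cycle killed by $\psi_v$. Also, outside a finite set of places, integral cycles on $U_v$ lift to integral cycles on $Y_v$, since the Brauer group of a finite field vanishes. These lifts too are killed by $\psi_v$.

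**Proposition 2.3.** *Let $p\in Z_0(U)$. Let $y_v\in Z_0(Y_v)$ be integral for almost all $v$ and satisfy $\pi_*y_v=p$ in $h_0(U_v)$ for all $v$. Then $\sum_v\psi_v(y_v)=0$.*

*Proof of Theorem 2.2, granting the proposition.* Let $\mathcal C$ be the quotient of $\bigoplus_v h_0(U_v)/n'$ by the integral cycles at the places outside a large finite set, and then by the image of $Z_0(U)$.

Suppose that $(y_v)\in\bigoplus_v Z_0(Y_v)$ maps to $0$ in $\mathcal C$. By the two remarks, we can modify it into a family as in Proposition 2.3 without changing the values $\psi_v(y_v)$. So $\sum\psi_v$ factors through a subgroup of $\mathcal C$. Any extension to a character of $\mathcal C$ is a law on $U$ with pull-back $\psi$. ∎

### 2.2. Proof of Proposition 2.3 for an affine curve

Assume that $U=T$ is an affine curve, and fix a closed point $y_0\in Y$. Choose a nonempty finite set $S$ containing the real places. We take it so large that the curve $\bar T$, its boundary and the algebra have good reduction outside $S$, that $p$, $y_0$ and the $y_v$ are integral there, and that $\psi_v$ kills integral cycles there.

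For $v\in S$, choose a smooth geometrically integral curve $\Gamma_v\subset Y_v$, finite over $T_v$, that contains $y_0$ and the support of $y_v$ [AK1]. Add a large multiple of $y_0$ to all the $y_v$, and its image to $p$. By Riemann–Roch on $\bar\Gamma_v$, we may then replace $y_v$, for $v\in S$, by a general effective divisor with the same class in $h_0(\Gamma_v)$. Such a divisor is reduced, avoids the ramification of $\Gamma_v\to T_v$, and has no two geometric points in one fibre.

The effective divisors on $T$ equivalent to $p$ in $h_0(T)$ are the divisors $p+\mathrm{div}(h)$, where $h$ lies in the affine space
$$\{h\in H^0(\bar T,\mathcal O(p)) : h|_{\partial T}=1\}.$$
Strong approximation away from the complex places gives a rational point of this space that is close to $\pi_*y_v$ for $v\in S$ and integral outside $S$. Let $p'$ be the corresponding divisor. It is integral outside $S$, because $h=1$ on the boundary.

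For $v\in S$, the divisor $p'$ lifts to a divisor $y'_v$ on $\Gamma_v$ close to $y_v$, and so $\psi_v(y'_v)=\psi_v(y_v)$. The algebra thus splits everywhere locally at each point of $p'$. By the Albert–Brauer–Hasse–Noether theorem, $p'$ lifts to a cycle $y\in Z_0(Y)$.

The cycles $y$ and $y'_v$ differ only by moving points inside fibres that are projective spaces. Therefore $\sum\psi_v(y_v)=\sum\psi_v(y)=0$. ∎

### 2.3. Proof of Proposition 2.3 in general

We construct a curve on which all the local relations hold modulo $n'$. Choose a finite set $S$ outside which $p$ and the $y_v$ are integral and the second remark of §2.1 applies.

*Step 1: separating the points in the relations.* For $v\in S$, write
$$p-\pi_*y_v=\varphi_{v*}\mathrm{div}(h_v),\qquad \mathrm{div}(h_v)=\sum_{i\in I_v}m_ie_i .$$
Here $\varphi_v:R'_v\to U_v$ is defined on a smooth affine curve, possibly disconnected, and $h_v=1$ on $\partial R'_v$.

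Since $k_v$ is algebraic over $k$, each map $e_i\to U_v$ comes from a morphism $\mathrm{Spec}(F_i)\to U$ and a place $w_i$ of the number field $F_i$. The same holds for the points of $y_v$.

Let $Z\to U$ be the disjoint union of the following finite $k$-schemes: the support of $p$; two copies $x_i,x'_i$ of each $\mathrm{Spec}(F_i)$; and the spectra of the number fields carrying the points of the $y_v$. Then $y_v$ comes from a cycle $\tilde y_v$ on $(Y\times_UZ)_v$, and
$$\tilde p=p+\sum_{v\in S}\sum_{i\in I_v}m_i(x_i-x'_i)\in Z_0(Z)$$
maps to $p$. Enlarge $S$ so that $Z\to U$ is integral outside $S$. At the new places, take $R'_v=\varnothing$ and let $\tilde y_v$ be a lift of $p$.

Fix $v\in S$. For $i\in I_v$, identify $e_i$ with the point of $x_i\otimes k_v$ given by $w_i$. The cycle
$$\tilde p-\pi_*\tilde y_v-\mathrm{div}(h_v)$$
is supported on the remaining points of $Z_v$, and its image in $Z_0(U_v)$ is zero. Group these remaining points according to their image $x\in U_v$. Embed each group in an affine line over $k_v(x)$, and map that line to $x$.

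Together with $R'_v$, these lines form a smooth affine curve $R_v\supset Z_v$ with a morphism to $U_v$. On it,
$$\tilde p-\pi_*\tilde y_v=0\quad\text{in }h_0(R_v).\tag{2.1}$$

*Step 2: embedding with trivial normal bundle.* Let $J\to U$ be a torsor under a vector bundle with affine total space (Jouanolou's device). Let $Q$ be the affine quadric of idempotent $2\times2$ matrices of rank one, and let $Q'$ be the total space of its tautological line bundle. Put $U'=J\times Q'\times\mathbf A^N$.

Lift $Z\to U$ to a closed immersion $Z\to U'$ whose component in $Q'$ is a constant point of the zero section. For large $N$, it extends to closed immersions $R_v\to U'_v$ over $U_v$.

The tautological bundle can be made to pull back to any line bundle on $R_v$. Indeed, every line bundle on an affine curve is a summand of $\mathcal O^2$, and $\mathrm{SL}_2(R_v)\to\mathrm{SL}_2(Z_v)$ is onto. The canonical bundle of $Q$ is trivial. We may therefore arrange that the normal bundle of $R_v$ has trivial determinant, and hence is trivial.

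Consequently, there is a tuple $\mathbf f_v$ of $\dim U'-1$ functions on $U'_v$ whose zero scheme contains $R_v$ as an open and closed subscheme.

*Step 3: deforming to a global curve.* Let $\mathbf F$ be the affine space over $k$ of tuples of $\dim U'-1$ functions that vanish on $Z$ and have degree at most a large bound. We choose the bound so that $\mathbf f_v\in\mathbf F(k_v)$ for $v\in S$. Let $g:\mathcal T\to\mathbf F$ be the family of zero schemes. By Bertini's theorem, its general fibre is a smooth geometrically integral affine curve containing $Z$.

Near $\mathbf f_v$, the cycle $\tilde p-\pi_*\tilde y_v$ is a relative Cartier divisor in the smooth locus of $g$, with support finite over the base. It thus defines a class in $H^2(-,Rg_!\mu_{n'})$, compatible with base change.

Over the henselisation at $\mathbf f_v$, this group equals $H^2_c(g^{-1}(\mathbf f_v),\mu_{n'})$ by proper base change. The class vanishes there by (2.1). It therefore vanishes on an étale neighbourhood of $\mathbf f_v$, and so at all $k_v$-points close to $\mathbf f_v$.

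By weak approximation in $\mathbf F$, we obtain a smooth geometrically integral affine curve $T\supset Z$ over $k$, mapping to $U$, such that
$$\tilde p-\pi_*\tilde y_v\in n'h_0(T_v)\qquad(v\in S).$$
After modifying $\tilde y_v$ by a cycle killed by $\psi_v$, this difference vanishes. For $v\notin S$, let $\tilde y_v$ be a lift of $\tilde p$. Its image in $Y_v$ is integral. Now apply §2.2 to $Y\times_UT\to T$. ∎

## 3. Twisted vector bundles and Picard schemes

In this section $V/k$ satisfies $(*)$, and $\mathcal O(1)$ is a very ample line bundle on $V$.

### 3.1. Twisted pairs

A *pair* over a $k$-scheme $\Theta$ is a triple $(B,H,\mathcal E)$. Here $B$ is an Azumaya algebra on $\Theta$, and $H$ and $\mathcal E$ are right $B$-modules on $\Theta$ and on $V\times\Theta$ respectively, locally free of the same rank.

Étale locally on $\Theta$, Morita equivalence turns $H$ and $\mathcal E$ into vector bundles $H'$ and $\mathcal E'$. We say that the pair has *type* $(\rho,a,b)$ if, on geometric fibres, $\mathcal E'$ has rank $\rho$, determinant $\mathcal O(a)$ and second Chern number $b$. We identify Morita equivalent pairs.

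A pair is *untwisted* if $B$ is split, and *trivial* if $\mathcal E=H\otimes\mathcal O$. Over a field $K$, its *class* is
$$\xi=[\mathcal E]-[H\otimes\mathcal O]\in K_0(V_K,B),$$
where $K_0(V_K,B)$ is the Grothendieck group of coherent $B$-modules on $V_K$. The class of an untwisted pair of type $(\rho,0,0)$ lies in $A_0(V_K)$.

**Lemma 3.1.** *Every element of rank $0$ in $K_0(V_K,B)$ is the class of a pair. Two pairs with the same rank and class are joined by a chain of pairs over $\mathbf A^1_K$, once a large enough trivial pair has been added to both.*

*Proof.* Let $\approx$ be the equivalence relation on locally free $B$-modules generated by identifying an extension with the direct sum of its two ends. Scaling the extension class realises each such identification by a family over $\mathbf A^1$. The group $K_0(V_K,B)$ is the group completion of the monoid of equivalence classes.

It therefore suffices to find, for each $\mathcal D$, a module $\mathcal D_1$ such that $\mathcal D\oplus\mathcal D_1$ is equivalent to a free module. This is possible because $\mathcal D$ is a quotient of a sum of copies of $B\otimes\mathcal O(-j)$, and $\mathcal O(-j)$ is a subbundle of a trivial bundle. ∎

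### 3.2. Determinantal curves

**Lemma 3.2.** *Over an algebraically closed field, let $\mathcal F$ be a vector bundle of rank $\rho\ge3$ on $V$ such that $\mathcal F(-1)$ is globally generated. Call $t:\mathcal O^\rho\to\mathcal F$ good if it has corank at most $1$ everywhere and $\det t$ defines an integral curve. The maps that are not good form a closed subset of codimension at least $2$.*

*Proof.* Fix general values for the first $\rho-1$ columns. They have corank $1$ along a finite reduced set $W$, and their cokernel is $I_W\otimes\det\mathcal F$. Hence the blow-up $\tilde V$ of $V$ along $W$ embeds in $\mathbf P(\mathcal F)$, whose tautological bundle is very ample. The last column cuts out a hyperplane section of $\tilde V$.

Outside a set of codimension $2$, this section contains no exceptional line. By the theory of Lefschetz pencils, we may also assume that it has at most one singular point, an ordinary node. Then $t$ has corank at most $1$, and the section maps isomorphically onto the curve $D=\{\det t=0\}$.

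If $D$ were reducible, we would have $D=D_1+D_2$ with $D_1\cdot D_2=1$. Since $D\cdot D_i\ge\rho\ge3$, this gives $D_i^2\ge2$, which contradicts the Hodge index theorem. So $t$ is good.

It follows that an irreducible divisor of maps that are not good cannot dominate the space of the first $\rho-1$ columns. It is thus stable under translations of the last column. It is also stable under the connected group $\mathrm{GL}_\rho$, hence under all translations. This is impossible. ∎

Consider a pair of type $(\rho,a,b)$ over a variety $\Theta$, with $\rho\ge3$. Call an integer $m$ *admissible* if, on geometric fibres, $\mathcal E'(m-1)$ is globally generated and $\mathcal E'(m)$ has no higher cohomology. All large $m$ are admissible.

Let $\Pi\subset|\mathcal O(a+\rho m)|$ be the space of geometrically integral curves, and let $g$ be their arithmetic genus. The cokernel of a good map $t:H'\otimes\mathcal O\to\mathcal E'(m)$ is a line bundle on such a curve. Its degree depends only on $m$ and the type. Fix $j$ such that $\mathcal L=\mathrm{Coker}(t)(j)$ has degree $d\ge2g+2$.

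Let $\mathcal P$ be the relative Picard scheme of degree $d$ over $\Pi$. It is smooth, quasi-projective and geometrically integral [AK2]. The $B$-linear maps $H\otimes\mathcal O\to\mathcal E(m)$ form a vector bundle over $\Theta$. The good ones form an open subset $\tilde\Theta$ to which Lemma 2.1 applies, and $\mathcal L$ defines a morphism
$$\tilde\Theta\longrightarrow\mathcal P.$$

In particular, a pair over a field $K$ gives points of $\mathcal P(K)$, which we call *attached* to it. By Lemma 2.1, any two of them are joined by an affine line in $\mathcal P$. The same holds for points attached to two members of a pair over $\mathbf A^1_K$, when $m$ is admissible for that family.

The scheme $\mathcal P$ carries two further structures.

*The Abel map.* Effective divisors of degree $d$ form a Severi–Brauer scheme $Y\to\mathcal P$. The universal divisor gives maps $\Gamma:h_0(Y_K)\to\mathrm{CH}_0(V_K)$, along which laws on $V$ pull back to laws on $Y$.

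A point attached to an untwisted pair of class $\xi$ lifts to some $y\in Y(K)$. If $D$ is the corresponding curve, then $\Gamma(y)=[\mathcal L]-[\mathcal O_D]$ in $K_0(V_K)$. Twisting by $\mathcal O(1)$ acts trivially on $\mathrm{CH}_0$. Hence, for two untwisted pairs of the same type,
$$\Gamma(y)-\Gamma(y')=\xi-\xi'.\tag{3.1}$$

*The universal pair.* A universal line bundle $\mathcal L$ exists étale locally on $\mathcal P$. Put
$$H'=H^0(\mathcal L),\qquad \mathcal E'=\mathrm{Ker}(H'\otimes\mathcal O_V\to\mathcal L).$$
The sheaves $\mathrm{End}(H')$ and $\mathcal E'\otimes H'^\vee$ descend to $\mathcal P$ and define a pair. At a point attached to a pair $(B,H,\mathcal E)$ of class $\xi$, the algebra of this universal pair is Morita equivalent to $B$. Its class there is
$$-\xi(m+j)+[H\otimes\mathcal O(j)]-[H\otimes\mathcal O(m+j)].\tag{3.2}$$

### 3.3. Extending a law to tuples of pairs

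Fix a type $(\rho,0,0)$, an integer $m$ and the resulting scheme $\mathcal P$. In this paragraph, pairs over fields have this type and $m$ is admissible for them. A law on $\mathcal P^s$ has a well-defined value on an $s$-tuple of pairs over $k_v$, even when their algebras differ.

**Proposition 3.3.** *Assume that $k$ has a complex place, and let $\psi$ be a law on $V$. Fix a place $u$ and two $s$-tuples of pairs over $k_u$. Assume that all these pairs have the same algebra, and that the sum of the classes is the same for both tuples. Then there is a law $\Psi$ on $\mathcal P^s$ such that:*

1. *$\Psi_u$ takes the same value on the two tuples;*
2. *for every $v$ and any two tuples of untwisted pairs over $k_v$, with classes $(\xi_i)$ and $(\xi'_i)$, the values of $\Psi_v$ differ by $\psi_v(\sum\xi_i-\sum\xi'_i)$.*

*Proof.* Let $B_1,\dots,B_s$ be the algebras of the $s$ universal pairs on $\mathcal P^s$. Let $\Theta\to\mathcal P^s$ be the fibre product of the Severi–Brauer schemes of the algebras $B_i\otimes B_1^{\rm op}$, for $i\ge2$. Over $\Theta$, the $B_i$ are Morita equivalent, so we can form the direct sum of the universal pairs.

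Points attached to the two given tuples lift to $\theta,\theta'\in\Theta(k_u)$. By (3.2), the direct sum has the same class at $\theta$ and at $\theta'$. Add to it a trivial pair over $\Theta$, so large that its members at $\theta$ and $\theta'$ are joined by a chain as in Lemma 3.1. Choose an integer admissible both for the pair over $\Theta$ and for this chain. Then §3.2 gives a second Picard scheme $\mathcal P'$, its Abel map $Y'\to\mathcal P'$, and morphisms
$$Y'\longrightarrow\mathcal P'\longleftarrow\tilde\Theta\longrightarrow\Theta\longrightarrow\mathcal P^s .$$

Pull the law $-\psi$ back to $Y'$ and descend it to $\mathcal P'$ by Theorem 2.2. Pull the result back to $\tilde\Theta$ and descend it to $\Theta$ by Lemma 2.1. Finally, descend it to $\mathcal P^s$ by repeated use of Theorem 2.2. Call the resulting law $\Psi$.

Property 1 holds because the points of $\mathcal P'$ attached to $\theta$ and $\theta'$ are joined by a chain of affine lines. Property 2 follows from (3.1) and (3.2). ∎

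## 4. Zero-cycles over a local field

Let $B$ be a central simple algebra of degree $\ell$ over a field $K$. Let $E$ be an étale $K$-algebra that splits $B$, and write $p:V_E\to V_K$ for the projection. Up to isomorphism, there is a unique right $B_E$-module $M_E$ that is free of rank $\ell$ over $E$. For a coherent sheaf $\mathcal G$ on $V_E$, put
$$I_B(\mathcal G)=p_*(\mathcal G\otimes_EM_E).$$
This defines a map $I_B:K_0(V_E)\to K_0(V_K,B)$. Over any field that splits $B$, Morita equivalence identifies $I_B$ with $p_*$.

For the rest of this section, $K=k_v$, and $V/K$ satisfies $(*)$ and has a zero-cycle $o$ of degree $1$.

We also attach to a division algebra $A$ of prime degree $\ell$, over any field, a class $A'\in H^2(-,\mu_\ell)$. Let $P$ be its Severi–Brauer variety. The class of $\omega_P^{-1}$ in $H^2(P,\mu_\ell)$ is geometrically trivial, so it comes from a unique class $A'$ over the ground field. It vanishes in $\mathrm{Br}(P)$, so $A'$ is a multiple of $[A]$. It is nonzero, because $\omega_P^{-1}$ generates $\mathrm{Pic}(P)$.

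**Proposition 4.1.** *If $G(V)=1$, then $A_0(V)=0$.*

*Suppose instead that $G(V)=\mathrm{Gal}(L/K)=\langle\sigma\rangle$ has prime order $\ell$. Let $A$ be a division algebra of degree $\ell$ over $K$. For every $z\in A_0(V)$, there are an étale algebra $E$ splitting $A$, a class $\zeta\in A_0(V_E)$, and a class $\eta\in K_0(V_L)$ of rank $0$ such that*
$$I_A(\eta)=I_A(\zeta)\quad\text{and}\quad z=p_*\zeta-p_*\eta .\tag{4.1}$$
*Moreover, $\gamma=c_1(\eta)$ has norm $0$. For every $\alpha\in H^2(V,\mu_\ell)$ with image $\bar\alpha$ in $\Lambda/\ell$, one has*
$$\alpha(z)=-(\bar\alpha\cdot\gamma)\,A'.\tag{4.2}$$

Here $A_0(V_E)$ consists of the classes of degree $0$ on each component. We write $G=G(V)$ and $N=\sum_{\tau\in G}\tau$.

**Lemma 4.2.** *Let $\gamma\in\Lambda$ satisfy $N\gamma=0$ and be orthogonal to $(\Lambda/\ell)^G$. Then $\gamma\in(1-\sigma)\Lambda$.*

*Proof.* By unimodularity, $\gamma=\ell\gamma_1+(1-\sigma)\gamma_2$. Then $N\gamma_1=0$, so $\ell\gamma_1=(\ell-N)\gamma_1$ lies in $(1-\sigma)\Lambda$. ∎

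Since $V$ has a zero-cycle of degree $1$, we have $\mathrm{Pic}(V_L)=\Lambda$, and $H^2(V,\mu_\ell)\to(\Lambda/\ell)^G$ is onto. The same is true over a number field.

*Proof of Proposition 4.1.* We bound $A_0(V)$ from above, and then construct enough classes of the form (4.1).

*Step 1: an upper bound.* Let $T$ be the torus $\Lambda\otimes\mathbf G_{\rm m}$. The Hochschild–Serre spectral sequence and the Kummer sequence give exact sequences
$$H^3(K,\mathbf Q/\mathbf Z(2))\to H^3(V,\mathbf Q/\mathbf Z(2))\to H^1(K,T_{\rm tors}),$$
$$0\to T(K)\otimes\mathbf Q/\mathbf Z\to H^1(K,T_{\rm tors})\to H^1(K,T)\to0 .$$
Let $r:H^3(V,\mathbf Q/\mathbf Z(2))\to H^1(K,T)$ be the resulting map. Let $\mathcal N$ be the subgroup of generically trivial classes.

Let $\mathcal D\subset\mathcal N$ be the image of $\Lambda\otimes L^*\otimes\mathbf Q/\mathbf Z$ under cup product and corestriction, with $L=K$ if $G=1$. This divisible group maps onto $T(K)\otimes\mathbf Q/\mathbf Z$. Hence $\mathrm{Ker}(r)$ is the sum of $\mathcal D$ and the constant classes. No nonzero constant class lies in $\mathcal N$, because of $o$. Therefore $\mathcal N/\mathcal D\simeq r(\mathcal N)$.

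The group $A_0(V)$ has finite exponent. By (R4), it is thus a quotient of $r(\mathcal N)$. If $G=1$, then $H^1(K,T)=0$, which proves the first assertion.

Now let $|G|=\ell$, and write $A=(\chi,a)$, where the character $\chi$ defines $L$. The class of $a$ generates $K^*/NL^*\simeq\mathbf Z/\ell$. By the Tate–Nakayama theorem, cup product with $a$ is an isomorphism $H^1(G,\Lambda)\to H^1(K,T)$.

Let $\gamma\in\hat H^{-1}(G,\Lambda)\simeq H^1(G,\Lambda)$. Choose a divisor $D$ on $V_L$ representing it, and a function $g\in K(V)^*$ with $\mathrm{div}(g)=p_*D$. The class $(\chi,g)$ lies in $\mathrm{Br}(V)$ and maps to $\pm\gamma$. Lift it to $\alpha_\gamma\in H^2(V,\mu_\ell)$. Then
$$r((a)\cup\alpha_\gamma)=\pm a\cup\gamma .$$
To see this, lift $\bar\alpha_\gamma$ to $\lambda\in\Lambda$ and take the coboundary of $\lambda\otimes a^{1/\ell}$.

Suppose that $a\cup\gamma\in r(\mathcal N)$. Then $[A]\cup(g)$ is a constant class in $H^3(K(V),\mathbf Q/\mathbf Z(2))$. If $v$ is finite, this constant is zero. If $v$ is real, it becomes zero after possibly changing the sign of $g$. By (R3), $g$ is then a reduced norm from $A\otimes K(V)$.

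Let $\Sigma\subset\hat H^{-1}(G,\Lambda)$ be the set of classes for which $g$ can be chosen to be a reduced norm. We have shown that
$$|A_0(V)|\le|\Sigma|.\tag{4.3}$$

*Step 2: relations in twisted $K$-theory.* Let $\mathcal R$ be the subgroup of
$$K_0(V_L)\times\bigoplus_EA_0(V_E)$$
defined by $I_A(\eta)=I_A(\zeta)$. The sum runs over the finite extensions of $K$ that split $A$. Extending scalars to $\bar K$ shows that such an $\eta$ has rank $0$, that $Nc_1(\eta)=0$, and that $p_*\eta\in A_0(V)$. We thus obtain two homomorphisms
$$c_1:\mathcal R\to\hat H^{-1}(G,\Lambda),\qquad z:\mathcal R\to A_0(V),\quad z(\eta,\zeta)=p_*\zeta-p_*\eta .$$

We claim that the image of $c_1$ contains $\Sigma$. Suppose that $p_*D=\mathrm{div}(\mathrm{Nrd}\,b)$, and put $\mathcal A=A\otimes\mathcal O_V=I_A(\mathcal O)$. The modules $I_A(\mathcal O(D))$ and $b^{-1}\mathcal A$ are lattices in $A\otimes K(V)$. At a point $x$ of codimension $1$, both have relative length $\ell\cdot\mathrm{ord}_x(p_*D)$ with respect to $\mathcal A$.

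The ring $\mathcal A_x$ has only one simple module, and $b^{-1}\mathcal A\simeq\mathcal A$. It follows that $I_A([\mathcal O(D)]-[\mathcal O])$ is a combination of classes of simple modules supported at closed points.

The simple module at a closed point $x$ is obtained by applying $I_A$ to a point of $V_E$. Here $E=K(x)$ if this field splits $A$, and $E=K(x)\otimes_KL$ otherwise. Hence
$$I_A([\mathcal O(D)]-[\mathcal O])=I_A(\zeta)$$
for some $\zeta\in\bigoplus_E\mathrm{CH}_0(V_E)$. Finally, $I_A(o_E)=\frac{[E:K]}{\ell}I_A(o_L)$. By subtracting multiples of $o$ from both sides, we can make every component of $\zeta$ have degree $0$. This proves the claim.

*Step 3: the formula (4.2).* The Severi–Brauer variety $P$ carries a vector bundle of rank $\ell$ with a left action of $A$, geometrically isomorphic to $\mathcal O(-1)^\ell$. Tensoring with it over $A$ sends $I_A(\mathcal G)$ to $p_*(\mathcal G\boxtimes\mathcal O(-1))$ on $V\times P$.

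Let $h$ denote a hyperplane of $P$ over a splitting field. For $(\eta,\zeta)\in\mathcal R$, with $z=z(\eta,\zeta)$, we obtain
$$z\boxtimes[\mathcal O_P]=p_*(\zeta\boxtimes[\mathcal O_h])-p_*(\eta\boxtimes[\mathcal O_h])\quad\text{in }K_0(V\times P).$$
Modulo $F^3$, this reads $z\times[P]=-p_*(\gamma\times h)$ in $\mathrm{CH}^2(V\times P)$, where $\gamma=c_1(\eta)$.

Let both sides act on $\alpha$ as correspondences, with values in $H^2(P,\mu_\ell)$. Since $p_*h$ is the class of $\omega_P^{-1}$, we obtain (4.2).

*Step 4: conclusion.* By (4.2) and Lemma 4.2, $\mathrm{Ker}(z)\subset\mathrm{Ker}(c_1)$. So the image of $z$ has at least $|\Sigma|$ elements. By (4.3), it is all of $A_0(V)$. ∎

## 5. Proofs of the main statements

### 5.1. Proof of Theorem 1.2

Let $(z_v)$ be an $\ell$-primary family orthogonal to $\mathrm{Br}(V)$. By restriction and corestriction, we may replace $k$ by an extension of degree prime to $\ell$. We may therefore assume that $k$ has a complex place and that $|G(V)|$ divides $\ell$. If $G(V)=1$, the family is zero by Proposition 4.1. So let $G(V)=\mathrm{Gal}(L/k)=\langle\sigma\rangle$ have order $\ell$.

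Let $\psi=(\psi_v)$ be a character of $\bigoplus_vA_0(V_v)$ that vanishes on the image of $A_0(V)$. It suffices to prove that
$$\sum_v\psi_v(z_v)=0 .\tag{5.1}$$
Fix a zero-cycle $o$ of degree $1$ on $V$, and extend $\psi_v$ to $\mathrm{CH}_0(V_v)$ by setting $\psi_v(o)=0$. By (R2), $\psi$ is a law on $V$.

**Local data.** Let $v_1,\dots,v_s$ be the places where $z_v\ne0$. None of them splits in $L$. Choose three further finite places $u,u',u''$ that are inert in $L$, with $\psi_u=0$. At each of these $s+3$ places, let $A$ denote the division algebra of invariant $1/\ell$.

Apply Proposition 4.1 to $z_{v_i}$. This gives classes $\eta_i$ and $\zeta_i$. Since $A_0(V_{L_{v_i}})=0$, the group $K_0(V_{L_{v_i}})$ is generated by line bundles and by $o$. We may therefore take $\eta_i\in K_0(V_L)$.

The invariant of $A'$ is the same at all the $v_i$, because the algebras $A$ at these places come from a single division algebra over $k$. By (4.2) and the Brauer–Manin condition, $\sum c_1(\eta_i)$ is orthogonal to $(\Lambda/\ell)^G$. By Lemma 4.2, it equals $(1-\sigma)\gamma$ for some $\gamma\in\Lambda$.

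Now $A_0(V_{L_u})=0$, and each $p_*\eta_i$ has degree $0$. Hence $\sum\eta_i=(1-\sigma)[\mathcal O(\gamma)]$ in $K_0(V_{L_u})$. Since $I_A\circ\sigma=I_A$, we conclude that
$$\sum_iI_A(\eta_i)=0\quad\text{in }K_0(V_u,A).\tag{5.2}$$

**Globalising the classes $\zeta_i$.** The class $\zeta_i$ is defined over an étale $k_{v_i}$-algebra whose degree is divisible by $\ell$, and which we may assume to be nonzero. Choose an étale $k$-algebra $E$ that has this localisation at $v_i$, and whose localisations at $u$ and $u'$ are powers of $L_u$ and $L_{u'}$.

For large $n$, the class $\zeta_i$ is the difference of two points of $\mathrm{Hilb}^n(V)(E\otimes k_{v_i})$, and $\mathrm{Hilb}^n(V)$ has a $k$-point. Apply (R5) to the Weil restriction of $\mathrm{Hilb}^n(V)^2$ from $E$ to $k$, and use (R2).

We obtain a number field $F_i$, totally split above $v_i$, $u$ and $u'$. With $E_i=E\otimes_kF_i$, we also obtain a class in $A_0(V_{E_i})$ that induces $\zeta_i$ at the places above $v_i$. We still call it $\zeta_i$. It vanishes at the places above $u$, because $A_0(V_{L_u})=0$.

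Fix one place of $F_i$ above each of $v_i$, $u$ and $u'$. These allow us to view objects over $F_i$ as objects over $k_{v_i}$, $k_u$ and $k_{u'}$.

**Choice of $\mathcal P$ and of $\Psi$.** Let $\rho$ be a large common multiple of $\ell$ and the degrees $[E_i:F_i]$. By Lemma 3.1, there are vector bundles $\mathcal G_i$ on $V_L$ and $\mathcal Z_i$ on $V_{E_i}$ with
$$[\mathcal G_i]=\eta_i+\rho/\ell,\qquad[\mathcal Z_i]=\zeta_i+\rho/[E_i:F_i].$$
Let $\mathcal G_0$ be the trivial bundle of rank $\rho/\ell$ on $V_L$.

Applying $I_B$ or $p_*$ to any of these bundles gives a pair of type $(\rho,0,0)$. Its geometric bundle $\mathcal E'$ does not depend on $B$.

By (4.1) and Lemma 3.1, after increasing $\rho$, the following pairs are joined by chains of families over $\mathbf A^1$:
$$I_A\mathcal G_i\ \text{ and }\ I_A\mathcal Z_i\ \text{ over }k_{v_i};\qquad I_A\mathcal Z_i\ \text{ and }\ I_A\mathcal G_0\ \text{ over }k_u.\tag{5.3}$$
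Choose $m$ admissible for all these bundles and chains, and let $\mathcal P$ be the corresponding Picard scheme.

By (5.2), Proposition 3.3 applies at $u$ to the tuples $(I_A\mathcal G_1,\dots,I_A\mathcal G_s)$ and $(I_A\mathcal G_0,\dots,I_A\mathcal G_0)$. Let $\Psi$ be the resulting law on $\mathcal P^s$.

**Comparison of places.** Fix an index $i$. Write a point of $\mathcal P^s$ as $(x,y)$, where $y$ is the $i$th coordinate and $x\in\mathcal P^{s-1}$. Let $v$ be one of our places, let $x\in\mathcal P^{s-1}(k_v)$, and let $\mathcal G$ be one of our bundles, defined over $k_v$. Put
$$\delta_{i,v}(x,\mathcal G)=\Psi_v(x,I_A\mathcal G)-\Psi_v(x,p_*\mathcal G).$$

**Lemma 5.1.** *Suppose that $x$, the bundle $\mathcal G$ and its étale algebra $E$ are defined over a number field $F\supset k$. Let $w_1,w_2,w_3$ be distinct non-complex places of $F$, of degree one over $k$, at which $E$ splits the algebra of invariant $1/\ell$. Then $\delta_i(x,\mathcal G)$ has the same value at $w_1$ and at $w_2$.*

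*Proof.* For $j=1,2$, let $B_j$ be the division algebra over $F$ with invariant $1/\ell$ at $w_j$, invariant $-1/\ell$ at $w_3$, and no other ramification. It has degree $\ell$ and is split by $E$.

Write the reciprocity relation for the $F$-point $(x,I_{B_j}\mathcal G)$, and subtract the relation for $(x,p_*\mathcal G)$. The terms cancel at every place where $B_j$ splits. What remains is the value of $\delta_i(x,\mathcal G)$ at $w_j$ and a term at $w_3$. The latter does not depend on $j$. ∎

Let $x_0\in\mathcal P^{s-1}(k)$ have all its coordinates attached to the trivial untwisted pair. Apply Lemma 5.1 at $v_i,u,u'$, first to $\mathcal G_i$ over $k$ and then to $\mathcal Z_i$ over $F_i$. This gives
$$\delta_{i,v_i}(x_0,\mathcal G_i)=\delta_{i,u}(x_0,\mathcal G_i),$$
$$\delta_{i,v_i}(x_0,\mathcal Z_i)=\delta_{i,u}(x_0,\mathcal Z_i)=\delta_{i,u}(x_0,\mathcal G_0).$$
The last equality uses (5.3), property 2 of $\Psi$, and $\psi_u=0$.

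At $v_i$, the relations (5.3) and (4.1) and property 2 give
$$\delta_{i,v_i}(x_0,\mathcal G_i)-\delta_{i,v_i}(x_0,\mathcal Z_i)=\psi_{v_i}(p_*\zeta_i-p_*\eta_i)=\psi_{v_i}(z_{v_i}).$$
Combining these equalities, we find
$$\psi_{v_i}(z_{v_i})=\delta_{i,u}(x_0,\mathcal G_i)-\delta_{i,u}(x_0,\mathcal G_0).\tag{5.4}$$

We next show that for $\mathcal G\in\{\mathcal G_0,\mathcal G_i\}$, the value $\delta_{i,u}(x,\mathcal G)$ does not depend on $x\in\mathcal P^{s-1}(k_u)$. We may assume that $s>1$. The point $x$ is algebraic over $k$, so a smooth geometrically integral affine curve over $k$ passes through $x$ and $x_0$.

By (R5), this curve has a point over an extension totally split at $u,u',u''$, close to $x$ above $u$ and close to $x_0$ above $u'$ and $u''$. Laws are locally constant along curves. Lemma 5.1 therefore gives
$$\delta_{i,u}(x,\mathcal G)=\delta_{i,u'}(x_0,\mathcal G),$$
and the right-hand side does not depend on $x$.

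**Conclusion.** We can now replace $p_*$ by $I_A$ in one coordinate at a time. This gives
$$\sum_i\delta_{i,u}(x_0,\mathcal G_i)=\Psi_u(I_A\mathcal G_1,\dots,I_A\mathcal G_s)-\Psi_u(p_*\mathcal G_1,\dots,p_*\mathcal G_s),$$
$$\sum_i\delta_{i,u}(x_0,\mathcal G_0)=\Psi_u(I_A\mathcal G_0,\dots,I_A\mathcal G_0)-\Psi_u(p_*\mathcal G_0,\dots,p_*\mathcal G_0).$$
The first terms on the right agree by property 1 of $\Psi$. The second terms agree by property 2, since $\psi_u=0$. Summing (5.4) over $i$ yields (5.1).

It remains to deduce (E) when $|G(V)|$ is squarefree. The cycle $o$ splits the complex (E) into two summands. One is the complex for $\mathrm{Spec}(k)$, which is exact by class field theory. By (R2), the other is
$$A_0(V)\to\bigoplus_vA_0(V_v)\to\mathrm{Hom}(\mathrm{Br}(V)/\mathrm{Br}(k),\mathbf Q/\mathbf Z).$$
We have just shown that it is exact at every prime. ∎

### 5.2. Proofs of Theorem 1.1 and of the corollaries

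*Proof of Theorem 1.1.* Over a dense open subset of $C$, the fibres $X_c$ satisfy $(*)$. For $H^1$ this is smooth proper base change. For $A_0$ it follows by specialising the decomposition of the diagonal, as in the proof of [W, Lemme 2.3].

On that open subset, the sheaves $R^2f_*\mu_n$ are locally constant. Hence $G(X_c)$ is a subquotient of $G(X_\eta)$, and has squarefree order.

If $X_c$ has an adelic point orthogonal to its Brauer group, it has a zero-cycle of degree $1$ by hypothesis. It then satisfies (E) by Theorem 1.2. Thus (R1) applies. ∎

*Proof of Corollary 1.3.* Since (E) is a birational invariant, we may take as generic fibre the del Pezzo surface of degree $1$
$$x^2+y^3+z^5w=aw^6\quad\text{in }\mathbf P(3,2,1,1).$$
It has the rational point $(1:-1:0:0)$.

The automorphism that multiplies $x,y,z$ by primitive roots of unity of orders $2,3,5$ is defined over $k$. On the orthogonal complement of the canonical class, it acts as the monodromy of the singularity $E_8$, up to a power prime to $30$. Its characteristic polynomial there is the $30$th cyclotomic polynomial, so its commutant is $\mathbf Q(\zeta_{30})$.

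The group $G(X_\eta)$ is a finite subgroup of the multiplicative group of this field. Its order therefore divides $30$, and Theorem 1.1 applies. ∎

*Proof of Corollary 1.4.* The surface has a rational point. Let $\iota\in G(V)$ be the given element, which is central. Let $H$ be an $\ell$-Sylow subgroup of the decomposition group at $v$, and let $F$ be its fixed field. Then $F$ has a place $w\mid v$ of local degree prime to $\ell$.

The element $\iota$ acts on $F$, and it acts as $-1$ on $\mathrm{Br}(V_F)/\mathrm{Br}(F)=H^1(H,\Lambda)$. Given an $\ell$-primary class $z\in A_0(V_v)$, let $z'$ be the family over $F$ equal to $z$ at $w$ and to $0$ elsewhere. Then $z'+\iota z'$ is orthogonal to $\mathrm{Br}(V_F)$.

By Theorem 1.2, this family comes from $A_0(V_F)$. The norm of such a class equals $2[F_w:k_v]z$ at $v$ and vanishes at all other places. The factor $2[F_w:k_v]$ is prime to $\ell$. ∎

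**Remark 5.2.** The hypothesis $\ell^2\nmid|G(V)|$ is used in two places. The local argument needs the criterion (R3), which concerns algebras of prime degree. The global argument needs the places $v_i$ and the auxiliary place $u$ to have the same decomposition group.

The restriction to surfaces also enters twice: in the determinantal construction of §3.2, and in the equality $\mathrm{CH}_0=\mathrm{CH}^2$. Theorem 2.2 itself holds in every dimension and for algebras of every degree. Finally, the method does not address hypothesis 2 of Theorem 1.1.
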